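\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Self-avoiding semiflexible polymers]{The Kinetic Limit of Self-avoiding Semiflexible Polymers in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give the Kratky--Porod chain of length $L$ in $\R^3$ a hard core of diameter $a$ and condition it not to touch itself. We prove that, as $L\to\infty$ and $a\sqrt L\to g<\infty$, the diffusively rescaled chain converges in law to the three-dimensional Edwards polymer measure. The coupling constant is $3\sqrt3\,\pi g/2$, the value given by Onsager's excluded volume, and $g$ need not be small. Self-contacts begin at $a\asymp L^{-1}$, but they first change the shape of the chain at $a\asymp L^{-1/2}$, where the limit is singular with respect to Wiener measure. We also obtain the convergence of the mean square end-to-end distance, the $L^1$ convergence of the position--orientation density, and the limit in a half-space.
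\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Excluded volume in polymer models}
The Kratky--Porod chain \cite{KP}, or wormlike chain, is the standard model of a stiff polymer. It is a curve of unit speed whose tangent performs a Brownian motion on the sphere. The joint density of position and orientation solves
\begin{equation}\label{FP}
\partial_t f+n\cdot\nabla_x f=\Delta_n f,
\end{equation}
where $t$ is the arc length. Rigorous results on semiflexible chains that may pass through themselves include those of Hryniv and Velenik \cite{HV} and of Jang and Vel\'azquez \cite{JV}. The latter observe that \eqref{FP} rests on the monomers having no volume. In \cite[Remark 1.1]{JV} they ask at what size of the monomers collisions set in, and whether some scaling of that size leads to a kinetic limit. We answer both questions for the continuous chain in $\R^3$.

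The expected answer is classical in polymer physics. A thin stiff chain should behave on large scales like the Edwards model \cite{Edw}, a Brownian path penalized by its self-intersections. The strength of the penalty should be the excluded volume of two thin rods, computed by Onsager \cite{Ons}. This is the two-parameter theory of wormlike chains; see \cite{YS,SJP} for the predictions and \cite{HPB} for simulations.

In three dimensions even the existence of the Edwards measure is a difficult theorem. It is due to Westwater \cite{W1,W3}. Bovier, Felder and Fr\"ohlich \cite{BFF} studied the model by the inequalities of \cite{BFS}, and Bolthausen \cite{B93,B02} gave a simpler construction. The closest results on its derivation from a microscopic model are those of Stoll \cite{Sto} in two dimensions and the preprint \cite{ABZ} in three; see \cite[Section 1.1]{AKLN} for an account. They concern simple random walk with a soft penalty that tends to zero, so that the walk still intersects itself. For strict self-avoidance, a Brownian limit is known in five or more dimensions \cite{HS}. To our knowledge, the three-dimensional Edwards measure has not been obtained before from a strictly self-avoiding chain, or from a semiflexible one.

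\subsection{The self-avoiding chain}
Let $(n_t)_{t\in\R}$ be the stationary Brownian motion on $\Sp$ with generator $\Delta_n$, let $\PP$ be its law, and put $X_t=\int_0^t n_s\,ds$. In these units $\E|X_t|^2\sim t$ as $t\to\infty$.

Fix a thickness $a\in(0,1]$. A \emph{contact} is a pair of times $(s,t)$ with
\[
t-s\ge 2a\quad\text{and}\quad |X_t-X_s|<a .
\]
The first condition discards points that are close only because they are neighbours along the chain. Let $Z_{a,L}$ be the probability that there is no contact in $[0,L]$, and let $\PP_{a,L}$ be $\PP$ conditioned on this event. We study the rescaled path
\[
\omega^L(s)=\sqrt{3/L}\;X_{sL},\qquad 0\le s\le1 .
\]

\subsection{Formal derivation of the limit}
Two thin rods of lengths $ds,dt$ and directions $n,n'$ exclude a volume $2a|n\times n'|\,ds\,dt$. The mean of $|n\times n'|$ is $\pi/4$. Given the large-scale shape of the chain, one therefore expects a Poisson number of contacts with mean
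\begin{equation}\label{formal}
\frac{\pi a}2\iint_{0<s<t<L}\delta(X_t-X_s)\,ds\,dt
=\frac{3\sqrt3\,\pi}{2}\,a\sqrt L\iint_{0<s<t<1}\delta\big(\omega^L(t)-\omega^L(s)\big)\,ds\,dt .
\end{equation}
For a Brownian path the last integral is infinite, and it does not converge even after its mean is subtracted.

\subsection{The Edwards measure}
Let $\nu_0$ be Wiener measure on $C([0,1];\R^3)$, and let $p_r$ be the centred Gaussian density with covariance $r\,\mathrm{Id}$. For $\delta\in(0,1)$ put
\[
J_{\delta,r}(\omega)=\int_0^{1-\delta}ds\int_{s+\delta}^1dt\;p_r\big(\omega(t)-\omega(s)\big).
\]
The limit $J_\delta=\lim_{r\to0}J_{\delta,r}$ exists $\nu_0$-almost surely; see \cite{Ros} and \cite[Proposition 2.1]{B93}. For every $\beta\ge0$ the probability measures
\[
\nu_{\beta,\delta}=\frac{e^{-\beta J_\delta}\,\nu_0}{\nu_0(e^{-\beta J_\delta})}
\]
converge weakly as $\delta\to0$ \cite{B93,B02}. The limit $\nu_\beta$ is the \emph{Edwards measure}. It coincides with Westwater's measure, and different values of $\beta$ give mutually singular measures; see \cite{W3} and \cite[Section 1.1]{AKLN}.

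\subsection{Main theorems}

\begin{theorem}[Kinetic limit]\label{main}
Let $L\to\infty$ and $a\sqrt L\to g\in[0,\infty)$. Then the law of $\omega^L$ under $\PP_{a,L}$ converges weakly in $C([0,1];\R^3)$ to $\nu_\beta$, where
\[
\beta=\frac{3\sqrt3\,\pi}{2}\,g .
\]
\end{theorem}

\begin{theorem}\label{props}
In the same limit the following statements hold.
\begin{enumerate}
\item (Onset of collisions) There are $c,C>0$ such that $e^{-CaL}\le Z_{a,L}\le e^{-caL}$ for large $L$.
\item (Swelling) We have $L^{-1}\E_{a,L}|X_L|^2\to\frac13\int|\omega(1)|^2\,d\nu_\beta$.
\item (Kinetic density) The density of $(\omega^L(1),n_L)$ under $\PP_{a,L}$ converges in $L^1(\R^3\times\Sp)$. The limit is the product of the density of $\omega(1)$ under $\nu_\beta$ and the uniform density on $\Sp$.
\item (Half-space) Let $b>0$ and $\mathcal O_b=\{\omega:\min_s\omega_1(s)>-b\}$. Then $\nu_\beta(\mathcal O_b)>0$, and the law of $\omega^L$ under $\PP_{a,L}(\,\cdot\mid\omega^L\in\mathcal O_b)$ converges weakly to $\nu_\beta(\,\cdot\mid\mathcal O_b)$.
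\end{enumerate}
\end{theorem}

There are thus two critical sizes. If $a\ll L^{-1}$, the free chain has no contact with high probability. If $L^{-1}\ll a\ll L^{-1/2}$, self-avoidance is a rare event, but the conditioned chain is still Brownian in the limit. At $a\asymp L^{-1/2}$ the limit is singular with respect to Wiener measure. We prove nothing about the regime $a\sqrt L\to\infty$, which contains the problem of the Flory exponent.

\subsection{Main difficulties and strategies}

\subsubsection{Short loops}
For $g>0$ the expected number of contacts of the free chain is of order $\sqrt L$, and nearly all of them close short loops. We must show that forbidding these has no effect on large scales. As in \cite{B93}, we move a cutoff on the loop length and sum the resulting covariances. The estimate of the covariances is different, because a hard core has no small potential in which to expand and the kernels are not Gaussian.

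A loop of length about $r$ occurs in a given window of that length with probability $O(a\sqrt r)$, and there are $L/r$ windows. We therefore need an arbitrary event in a window to have influence $O((r/L)^\theta)$ on macroscopic observables, with $\theta>1/2$. A decomposition into concentric shells gives exactly $\theta=1/2$. Applying this bound a second time, to a larger window, gives $\theta=3/5$. We work with normalized measures throughout, so no counterterm has to be computed.

\subsubsection{A priori estimates}
The argument needs bounds on the self-avoiding chain itself. We prove them by induction on the length, uniformly over all sets of forbidden pairs. This use of repulsion and a bootstrap is in the spirit of \cite{BFS,BFF}. It covers small $a\sqrt L$. To reach every $g$ we stretch finitely many pieces in one direction and argue as in the Lov\'asz local lemma.

\subsubsection{Long loops}
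The expected number of contacts that close macroscopic loops is bounded. We replace their indicators one at a time by smooth functions, in the manner of Lindeberg. Onsager's constant enters as the Minkowski content of a random surface.

\subsection{Outline of the paper}
Section \ref{s:free} treats the free chain. Section \ref{s:contact} states the a priori hypotheses and derives contact estimates from them. Section \ref{s:short} removes the short loops under these hypotheses, and Section \ref{s:apriori} verifies the hypotheses. Section \ref{s:long} deals with the long loops. The main theorems are proved in Section \ref{s:proofs}. Appendix \ref{app} contains the estimates for the fundamental solution of \eqref{FP}.

\section{The free chain}\label{s:free}
In this section we set up the notation and estimate the probability of a single contact.

\subsection{Weights and kernels}
The measure $dn$ is the uniform probability on $\Sp$. Intervals of time are half-open. For $I=[s,t)$ we write $Y_I=X_t-X_s$ and $\tau_I=(n_s,Y_I,n_t)$. We write $I\con I'$ for the event that some contact has one time in $I$ and the other in $I'$.

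A \emph{weight} on $I$ is an integrable real function $f$ of $(n_u)_{s\le u\le t}$ that is invariant under the action of $O(3)$. By invariance, $\E[f\mid n_s]=\E[f\mid n_t]=\E f$. Hence $f$ is independent of the past $\zeta_-=(n_u)_{u\le s}$, and it is also independent of the future $\zeta_+=(n_u)_{u\ge t}$. In particular, \emph{weights on disjoint intervals are independent}.

The \emph{kernel} $k[f](n,x,n')$ is the density, with respect to $dn\,dx\,dn'$, of the image of $f\PP$ under $\tau_I$. It exists by Lemma \ref{free} below, and it is $O(3)$-invariant. For weights on adjacent intervals the Markov property gives $k[ff']=k[f]\circ k[f']$, where
\[
(k\circ k')(n,x,n'')=\iint k(n,y,n')\,k'(n',x-y,n'')\,dy\,dn' .
\]
For an invariant kernel, the integral of $|k|$ over $x$ and one of the two directions equals $\|k\|_1$. With $\|k\|_{(t)}=\|(1+|x|^2/t)k\|_1$ it follows that
\begin{equation}\label{young}
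\begin{gathered}
\|k\circ k'\|_1\le\|k\|_1\|k'\|_1,\qquad
\|k\circ k'\|_{(t)}\le2\|k\|_{(t)}\|k'\|_{(t)},\\
\|k\circ k'\|_\infty\le\min\{\|k\|_1\|k'\|_\infty,\ \|k\|_\infty\|k'\|_1\}.
\end{gathered}
\end{equation}

We say that $\Phi$ \emph{sees only the displacement of $I$} if $\Phi=\Phi(\zeta_-,Y_I,\zeta_+)$. In that case the Markov property and reversibility give
\begin{equation}\label{cut}
\E[f\Phi]=\iint\PP(d\zeta_-)\,\PP(d\zeta_+)\int_{\R^3}k[f](n_s,x,n_t)\,\Phi(\zeta_-,x,\zeta_+)\,dx .
\end{equation}
In such an expectation we may therefore replace $f$ by the weight $\E[f\mid\tau_I]$, whose $L^1$ norm is $\|k[f]\|_1$.

Let $q_t$ be the kernel of the weight $1$ on an interval of length $t$. Let $G_t=p_{t/3}$, regarded also as a kernel that does not depend on $n,n'$. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{free}
\begin{enumerate}
\item For all $t>0$, $\|q_t\|_\infty\le C(t^{-3/2}+t^{-15})$.
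\item As $t\to\infty$, $t^{3/2}\|q_t-G_t\|_\infty+\|q_t-G_t\|_1\to0$.
\item We have $\E|X_t|^{20}\le Ct^{10}$, and the law of $\omega^L$ under $\PP$ converges to $\nu_0$.
\end{enumerate}
\end{lemma}

\subsection{The probability of a contact}

\begin{lemma}\label{gap}
Let the interval $D$ lie between the intervals $B$ and $B'$. Let $w\ge0$ be a weight on $D$, and let $\Phi_-,\Phi_+\ge0$ be functions of the past and of the future of $D$, respectively. Then
\[
\E[\Phi_-w\Phi_+;\,B\con B']\le Ca(a+|B|)(a+|B'|)\,\|k[w]\|_\infty\,\E\Phi_-\,\E\Phi_+ .
\]
\end{lemma}

\begin{proof}
Fix the past and the future of $D$. The values of $Y_D$ that produce a contact lie in the $a$-neighbourhood of a translate of the surface $X(B)-X(B')$. Since $X$ has unit speed, this neighbourhood is covered by $(1+|B|/a)(1+|B'|/a)$ balls of radius $3a$. Now apply \eqref{cut}.
\end{proof}

\begin{lemma}\label{local}
For each $T$ there are $c_T,C_T>0$ such that the probability of a contact in $[0,T)$ is at most $\min\{C_Ta,1-c_T\}$ for all $a\in(0,1]$.
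\end{lemma}

\begin{proof}
If $(s,t)$ is a contact, the mean of $n$ over $[s,t]$ has norm less than $1/2$. So $n$ oscillates by more than $1/2$ on $[s,t]$. This gives the bound $1-c_T$.

Let $r\in\{2a,4a,8a,\dots\}$ with $r\le T$, and let $u\in(r/4)\mathbb Z$. Consider the contacts with $r\le t-s<2r$ and $s\in B=[u,u+r/4)$. They satisfy $t\in B'=[u+r,u+3r)$. Cut $[u,u+3r)$ into twelve equal intervals. On one of them $n$ oscillates by at least $1/24$, an event of probability at most $Ce^{-c/r}$. The second and third intervals lie between $B$ and $B'$, and one of these two differs from the oscillating one. We take it as $D$ in Lemma \ref{gap}, with $w=1$. By Lemma \ref{free}, the probability of such a contact is at most $C_Tar^{-13}e^{-c/r}$. Summing over the $O(T/r)$ values of $u$ and over $r$ gives $C_Ta$.
\end{proof}

\begin{lemma}[Excluded volume]\label{onsager}
Let $X,X'$ be independent free chains of length $\ell\le1$, and let $v_a$ be the volume of $\{x:\operatorname{dist}(X[0,\ell],x+X'[0,\ell])<a\}$. Then $v_a\le Ca$, and $a^{-1}\E[v_a\mid X]\to\pi\ell^2/2$ in $L^1$ as $a\to0$.
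\end{lemma}

\begin{proof}
The set is the $a$-neighbourhood of $\Sigma=\{X_s-X'_t:0\le s,t\le\ell\}$, so $v_a\le Ca$ as in Lemma \ref{gap}. For a Lipschitz image of a compact planar set, the Minkowski content equals the Hausdorff measure \cite[3.2.39]{Fed}. Thus $v_a/(2a)\to\mathcal H^2(\Sigma)$.

For fixed $(s,t)$, almost surely no other pair $(s',t')$ has the same image. To see this, suppose for instance that $s'\ne s$, and choose an interval $D$ with rational endpoints between $s$ and $s'$. The coincidence forces $Y_D$ into a Lipschitz image of a planar set, determined by $X'$ and the directions outside $D$. This has probability zero by \eqref{cut}. Fubini's theorem and the area formula now give $\mathcal H^2(\Sigma)=\iint|n_s\times n'_t|\,ds\,dt$ almost surely. Since $\int|n\times n'|\,dn'=\pi/4$, bounded convergence finishes the proof.
\end{proof}

\subsection{A contraction estimate}
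A kernel of total mass zero becomes smaller when it is placed between two nearly Gaussian kernels.

\begin{lemma}\label{contraction}
There are absolute constants $M\ge3$ and $\eta_0\in(0,1/48]$ with the following property. Let $t>0$ and $s=(M-1)t/2$. Let $k',k'',\sigma$ be invariant kernels with $\|k'-G_s\|_{(s)}\le\eta_0$, $\|k''-G_s\|_{(s)}\le\eta_0$ and $\int\sigma=0$. Then
\[
\|k'\circ\sigma\circ k''\|_{(Mt)}\le M^{-9/10}\|\sigma\|_{(t)} .
\]
\end{lemma}

\begin{proof}
We have $t\le s\le Mt$ and $\|G_s\|_{(s)}=2$. By \eqref{young}, replacing $k'$ and $k''$ by $G_s$ costs at most $24\eta_0\|\sigma\|_{(t)}$. The function $\bar\sigma(z)=\iint\sigma(n,z,n')\,dn\,dn'$ is even and has integral zero. Hence
\[
G_s\circ\sigma\circ G_s=\frac12\int\bar\sigma(z)\big(G_{2s}(x+z)+G_{2s}(x-z)-2G_{2s}(x)\big)\,dz .
\]
The bracket has $\|\cdot\|_{(s)}$-norm at most $C|z|^2/s$. This follows from Taylor's formula if $|z|^2\le s$, and from the triangle inequality otherwise. So the main term has norm at most $C_0M^{-1}\|\sigma\|_{(t)}$. Choose $M$ with $C_0M^{-1}\le M^{-9/10}/2$, and put $\eta_0=M^{-9/10}/48$.
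\end{proof}

\section{Contacts between self-avoiding pieces}\label{s:contact}
We shall switch the constraints off gradually, so we allow any subset of them.

\subsection{The a priori hypotheses}
Let $\Gamma\subset\{(s,t):t-s\ge2a\}$. A \emph{$\Gamma$-contact} is a contact that belongs to $\Gamma$. Let $A_I$ be the event that there is no $\Gamma$-contact in $I\times I$. It is measurable because $|X_t-X_s|<a$ is an open condition. Put
\[
Z(I)=\PP(A_I),\qquad\chi_I=\one_{A_I}/Z(I),\qquad k_I=k[\chi_I].
\]
If $I$ is split into two intervals $I',I''$, then $Z(I)\le Z(I')Z(I'')$ by independence.

\begin{definition}
Let $\Lambda\ge4$. We say that $\HH(\Lambda,T)$ holds if $a^2T\le\Lambda$ and, for every $\Gamma$ and every interval $I$ with $|I|\le T$:
\begin{enumerate}
\item[(H1)] $\|k_I\|_\infty\le\Lambda|I|^{-3/2}$ if $|I|\ge1$;
\item[(H2)] $\E[\chi_I|Y_I|^{20}]\le\Lambda|I|^{10}$;
\item[(H3)] $Z(I')Z(I'')\le\Lambda Z(I)$, and hence $\chi_I\le\Lambda\chi_{I'}\chi_{I''}$, for every splitting of $I$;
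\item[(H4)] $\|k_I-G_{|I|}\|_{(|I|)}\le\eta_0$ if $\Lambda\le|I|\le T/\Lambda$.
\end{enumerate}
\end{definition}

The condition becomes weaker when $\Lambda$ increases or $T$ decreases. In this section and the next, constants depend only on $\Lambda$.

\subsection{Contact estimates}

\begin{lemma}\label{contact}
Assume $\HH(\Lambda,T)$. Cut an interval into pieces, give each piece a nonnegative weight of mean one, and let $\QQ$ have the product of the weights as its density with respect to $\PP$. Call a piece $I$ \emph{regular} if $|I|\le T$ and its weight is $\chi_I$. Let $I,I'$ be two pieces, with $I'$ regular.
\begin{enumerate}
\item If a regular piece of length at least $\ell\ge1$ lies between $I$ and $I'$, then $\QQ(I\con I')\le Ca(1+|I|)\ell^{-1/2}$.
\item If $I$ is regular and adjacent to $I'$, then $\QQ(I\con I')\le Ca(1+|I|)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be a subinterval of a regular piece, with $|D|\ge1$, lying between $B$ and $B'$. We split off $\chi_D$ by (H3), and apply Lemma \ref{gap} and (H1). This gives
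\begin{equation}\label{basic}
\QQ(B\con B')\le Ca(1+|B|)(1+|B'|)|D|^{-3/2}.
\end{equation}
We may assume that $I$ precedes $I'$ and that $I'$ starts at time $0$.

(1) Take $B=I$. For $B'=I'\cap[0,\ell)$ let $D$ be the intermediate piece. For $B'=I'\cap[r,2r)\neq\emptyset$, with $r=2^i\ell$, let $D=[0,r)$. The bounds \eqref{basic} sum to $Ca(1+|I|)\ell^{-1/2}$.

(2) By (H3) and Lemma \ref{local}, a contact inside $(I\cup I')\cap[-1,1)$ has $\QQ$-probability at most $Ca$. Every other contact $(s,t)\in I\times I'$ falls, for some $r=2^i\ge1$, into one of two cases. If $t\in[r,2r)$ and $s\in[-2r,0)$, then \eqref{basic} with $D=[0,r)$ gives $Ca(1+\min\{r,|I|\})r^{-1/2}$. If $s\in[-2r,-r)$ and $t\in[0,2r)$, then $r\le|I|$, and $D=[-r,0)$ gives $Car^{1/2}$. Now sum over $r$.
\end{proof}

Let $I,I'$ be adjacent intervals, in either order, with $|I\cup I'|\le T$. Part (2) and (H3) give
\begin{equation}\label{ratio}
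1\ge\frac{Z(I\cup I')}{Z(I)Z(I')}\ge\max\big\{\Lambda^{-1},\,1-Ca\sqrt{1+|I|}\big\}\ge e^{-C'a\sqrt{1+|I|}} .
\end{equation}

\section{Removal of the short loops}\label{s:short}
Throughout this section we assume $\HH(\Lambda,L)$. We fix \emph{marked times} $0=t_0<\dots<t_N=L$ and a measurable function $\psi$ of the variables $\tau_{[t_{i-1},t_i)}$ with $|\psi|\le1$. We write $\E_\Gamma\psi=\E[\chi_{[0,L)}\psi]$.

\subsection{The influence of a window}
Fix $\Gamma$ and put $\bar\psi=\psi-\E_\Gamma\psi$. Let $W\subset[0,L)$ be an interval, and let $W^-,W^+$ be the parts of $[0,L)$ before and after it. Let $H_W$ be the indicator that every $\Gamma$-contact in $[0,L)^2$ lies in $W\times W$. For a weight $f$ on $W$ define
\[
R_W(f)=\frac{\E[fH_W\bar\psi]}{Z(W^-)Z(W^+)},\qquad
\|f\|_W=\E\Big[|f|\Big(1+\frac{|Y_W|^2}{|W|}\Big)\Big].
\]
We have $H_W\le\one_{A_{W^-}}\one_{A_{W^+}}$ and $\one_{A_W}H_W=\one_{A_{[0,L)}}$. Therefore
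\begin{equation}\label{trivial}
|R_W(f)|\le2\E|f|,\qquad R_W(\chi_W)=0 .
\end{equation}

\begin{proposition}\label{influence}
Let $|W|\ge\Lambda$, and let $d$ be the distance from the midpoint of $W$ to the marked times. Then every weight $f$ on $W$ satisfies
\[
|R_W(f)|\le C\min\{1,|W|/d\}^{3/5}\,\|f\|_W .
\]
\end{proposition}

\begin{proof}
Let $\|f\|_W=1$ and $\rho=|W|/d$. By \eqref{trivial} we may assume that $\rho$ is small.

Let $W_j$ be the interval with the same midpoint as $W$ and length $\ell_j=M^j|W|$. Let $J$ be the largest integer with $\ell_J\le d/\Lambda$. Then $W_J$ contains no marked time, and
\begin{equation}\label{scales}
M^J\asymp\rho^{-1},\qquad a\sqrt{\ell_j}\le C(\rho M^j)^{1/2},
\end{equation}
because $a^2\le\Lambda/L\le\Lambda/d$. We cut $[0,L)$ into \emph{shells}. The shell $S_0$ consists of $W$. For $1\le j\le J$ the shell $S_j$ consists of the two intervals of $W_j\setminus W_{j-1}$. Finally $S_{J+1}=\{W_J^-,W_J^+\}$.

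Put $\chi^j=\prod_{I\in S_j}\chi_I$. For $i\le j$ let $V_{ij}$ be the indicator of a $\Gamma$-contact between two different intervals, one from $S_i$ and one from $S_j$. For $0\le k\le J$ and a weight $h$ on $W_k$, put
\[
R_k(h)=\E\Big[h\,\bar\psi\prod_{j=k+1}^{J+1}\Big(\chi^j\prod_{i\le j}(1-V_{ij})\Big)\Big].
\]
Then
\begin{equation}\label{compare}
R_{W_k}(h)=c_kR_k(h),\qquad c_k=\frac{\prod_{j>k}\prod_{I\in S_j}Z(I)}{Z(W_k^-)Z(W_k^+)}\in[1,C].
\end{equation}
The bounds on $c_k$ follow by splitting off one shell at a time with \eqref{ratio}, since $\sum_{j\le J}a\sqrt{\ell_j}\le C$.

\smallskip\noindent\textbf{Step 1: centring.}
Let $\Theta=\chi^1(1-V_{01})(1-V_{11})$. By (H3), $\E[\chi_W\Theta]\ge\Lambda^{-2}$. So $\alpha=\E[f\Theta]/\E[\chi_W\Theta]$ satisfies $|\alpha|\le\Lambda^2$. Define
\[
f_1=(f-\alpha\chi_W)\Theta,\qquad F=|f|+|\alpha|\chi_W,\qquad f_j=f_1\chi^2\cdots\chi^j .
\]
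By \eqref{trivial}, $R_0(f)=R_1(f_1)$. Moreover $\E f_j=0$ and $|f_1|\le F\chi^1$. By (H2), both $\|F\|_W$ and $\|k[f_1]\|_{(\ell_1)}$ are bounded. The intervals of $S_1,\dots,S_J$ have lengths in $[\Lambda,L/\Lambda]$. Thus (H4) allows us to iterate Lemma \ref{contraction}, and we obtain
\begin{equation}\label{decay}
\|k[f_j]\|_1\le CM^{-9j/10},\qquad1\le j\le J .
\end{equation}

\smallskip\noindent\textbf{Step 2: contacts between shells.}
Let $0\le i\le J$ and $\max\{i,2\}\le j\le J+1$, and put $i_*=\max\{i-2,0\}$. We claim that every weight $w\ge0$ on $W_{i_*}$ satisfies
\begin{equation}\label{shell}
\E\Big[wV_{ij}\prod_{l>i_*}\chi^l\Big]\le Ca\,\ell_i\,\ell_j^{-1/2}\,\E w .
\end{equation}
Take different intervals $I\in S_i$ and $I'\in S_j$. If they are adjacent, then $j=i+1$ and $i\ge1$, and Lemma \ref{contact}(2) applies. Otherwise an interval of $S_{j-1}$ lies between them. It is regular because $j-1>i_*$, and its length is comparable to $\ell_j$. So Lemma \ref{contact}(1) applies.

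\smallskip\noindent\textbf{Step 3: the exponent $1/2$.}
We show that
\begin{equation}\label{first}
|R_k(f_k)|\le C\rho^{1/2}M^{-2k/5},\qquad1\le k\le J .
\end{equation}
For $0\le i\le J+1$ let
\[
\Pi_i=\prod_{j>k}\ \prod_{i\le i'\le j}(1-V_{i'j}).
\]
Then
\[
R_k(f_k)=\E[f_{J+1}\Pi_{J+1}\bar\psi]+\sum_{i=0}^J\E[f_{J+1}(\Pi_i-\Pi_{i+1})\bar\psi].
\]
The function $\chi^{J+1}\Pi_{J+1}\bar\psi$ sees only the displacement of $W_J$. By \eqref{cut} and \eqref{decay}, the first term is bounded by $C\rho^{9/10}\le C\rho^{1/2}M^{-2k/5}$.

In the $i$th term of the sum we have $|\Pi_i-\Pi_{i+1}|\le\sum_{j\ge\max\{i,k+1\}}V_{ij}$. If $i\le2$, we use $|f_1|\le F\chi^1$ and apply \eqref{shell} with $w=F$. If $i\ge3$, the factor multiplying $f_{i-2}$ sees only the displacement of $W_{i-2}$. We first replace $f_{i-2}$ by $\E[f_{i-2}\mid\tau_{W_{i-2}}]$, and only then take absolute values and apply \eqref{shell} and \eqref{decay}. In both cases the term is bounded by
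\[
CM^{-9i/10}\,a\,\ell_i\,\ell_{\max\{i,k\}}^{-1/2}.
\]
This bound increases geometrically for $i\le k$ and decreases geometrically for $i\ge k$. The sum is therefore at most $CM^{-9k/10}a\sqrt{\ell_k}$, and \eqref{first} follows from \eqref{scales}.

Take $k=1$ in \eqref{first}. Together with \eqref{trivial}, this proves
\begin{equation}\label{half}
|R_W(f)|\le C(|W|/d)^{1/2}\|f\|_W
\end{equation}
for \emph{every} window of length at least $\Lambda$ and every weight on it.

\smallskip\noindent\textbf{Step 4: the exponent $3/5$.}
Let $B_k$ be the indicator that $V_{ij}=1$ for some $i\le j$ with $2\le j\le k$. Then
\begin{equation}\label{second}
R_1(f_1)=R_k(f_k)-R_k(f_kB_k).
\end{equation}
We estimate the norm of the weight $f_kB_k$ on $W_k$. Put
\[
w=F\Big(1+\frac{|Y_W|^2}{|W|}\Big),\qquad \Xi=\ell_k^{-1/2}\sum_{j=1}^k\sum_{I\in S_j}|Y_I| .
\]
Then $\|f_kB_k\|_{W_k}\le2\E[w\chi^1\cdots\chi^kB_k(1+\Xi^2)]$ and $\E w\le C$. Consider the probability measure with density proportional to $w\chi^1\cdots\chi^k$. Under it, $\Xi$ is bounded in $L^{20}$, by (H2) and Minkowski's inequality. By \eqref{shell}, the event $B_k=1$ has probability at most
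\[
C\sum_{j\le k}\sum_{i\le j}a\,\ell_i\,\ell_j^{-1/2}\le C(\rho M^k)^{1/2}.
\]
H\"older's inequality gives $\|f_kB_k\|_{W_k}\le C(\rho M^k)^{9/20}$.

Now apply \eqref{half} to the window $W_k$ and the weight $f_kB_k$. With \eqref{compare}, \eqref{first} and \eqref{second} we obtain
\[
|R_W(f)|\le C\rho^{1/2}M^{-2k/5}+C(\rho M^k)^{19/20}.
\]
As $\rho$ is small, we can choose $1\le k\le J$ with $M^k\asymp\rho^{-1/4}$. Both terms are then $O(\rho^{3/5})$.
\end{proof}

\subsection{Summation over the windows}

\begin{proposition}\label{removal}
Let $\Lambda\le m\le L$ and $\Gamma^m=\{(s,t)\in\Gamma:t-s\ge m\}$. Then
\[
|\E_\Gamma\psi-\E_{\Gamma^m}\psi|\le CN\,(a^2L)^{9/20}\,(m/L)^{1/20}.
\]
\end{proposition}

\begin{proof}
We may assume $\Gamma\subset[0,L)^2$. We divide $\Gamma\setminus\Gamma^m$ into groups, indexed by $r\in\{\Lambda,2\Lambda,4\Lambda,\dots\}$ with $r\le2m$ and by integers $0\le b<L/r$. The group $(r,b)$ consists of the pairs with $s\in[br,(b+1)r)$ and $t-s<r$, and also $t-s\ge r/2$ if $r>\Lambda$. It lies in $W\times W$, where $W=[br,(b+2)r)\cap[0,L)$.

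We add the groups to $\Gamma^m$ one at a time. Let $\Gamma'\subset\Gamma''$ be the sets before and after one step, and let $K$ be the event that the added group contains a contact. We use a prime for objects defined with $\Gamma'$, and define $\bar\psi$ and $R_W$ with $\Gamma''$. Note that $H_W$ and $Z(W^\pm)$ are the same for both sets. The integral of $\bar\psi$ over $A'_{[0,L)}\setminus K$ vanishes. So, with $f=\one_K\chi'_W$,
\[
\E_{\Gamma'}\psi-\E_{\Gamma''}\psi=\E[\chi'_{[0,L)}\one_K\bar\psi]
=\frac{Z(W^-)Z'(W)Z(W^+)}{Z'([0,L))}\,R_W(f).
\]
The fraction is at most $\Lambda^2$ by (H3).

Next, $\E f\le Ca\sqrt r$. For $r=\Lambda$ this follows from Lemma \ref{local}. For $r>\Lambda$, cut $[br,(b+1)r)$ into four equal intervals $B$. Apply \eqref{basic} to each, with $D$ the next interval of length $r/4$ and $B'$ the part of $W$ after $D$. H\"older's inequality and (H2) then give $\|f\|_W\le C(a^2r)^{9/20}$.

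For each $r$ at most two windows are truncated at $L$, and for these we use \eqref{trivial}. For the others we use Proposition \ref{influence}. Their midpoints are spaced by $r$, so the factors $\min\{1,|W|/d\}^{3/5}$ sum to at most $CN(L/r)^{2/5}$. The total error is at most
\[
CN\sum_r(a^2r)^{9/20}(L/r)^{2/5}=CN(a^2L)^{9/20}\sum_r(r/L)^{1/20}.
\]
The sum is geometric, and the proposition follows.
\end{proof}

\section{Uniform-in-$a$ estimates}\label{s:apriori}
In this section we verify the hypotheses used so far.

\begin{proposition}\label{apriori}
For every $g_0<\infty$ there are $\Lambda$ and $a_0>0$ such that $\HH(\Lambda,g_0^2/a^2)$ holds for all $a\le a_0$.
\end{proposition}

\subsection{Weak coupling}
Given $\Lambda_0\ge4$ and $\eta\in(0,1)$, let $\mathbf B(T)$ be the following statement: for every $\Gamma$ and every $|I|\le T$, (H1) and (H2) hold with the constant $\Lambda_0$, (H3) holds with the constant $2$, and $\|k_I-q_{|I|}\|_1\le\eta$.

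\begin{lemma}\label{weak}
There are absolute constants $\Lambda_0,\eta,\Lambda_1$ and $\eps_*\in(0,1]$ such that, for small $a$, both $\mathbf B(\eps_*^2/a^2)$ and $\HH(\Lambda_1,\eps_*^2/a^2)$ hold. Moreover, the inequality in (H4) holds whenever $\Lambda_1\le|I|\le\eps_*^2/a^2$.
\end{lemma}

\begin{proof}
We choose the constants in the order $\Lambda_0,\eta,\Lambda_1,\eps_*$.

Suppose that $\mathbf B(T)$ holds with $T\ge4$. Let $T<|I|\le2T$, let $I',I''$ be the halves of $I$, and put $t=|I|/2$. Assume for the moment that $\chi_I\le2\chi_{I'}\chi_{I''}$. Writing $k_{I'}=q_t+(k_{I'}-q_t)$ and using \eqref{young}, we get
\begin{equation}\label{rec1}
|I|^{3/2}\|k_I\|_\infty\le2^{5/2}(C+\eta\Lambda_0).
\end{equation}
For $1\le j\le19$, the bound $k_{I'}\le q_t+(k_{I'}-q_t)_+$ and H\"older's inequality give
\[
t^{-j/2}\,\E[\chi_{I'}|Y_{I'}|^j]\le C+\eta^{1/20}\Lambda_0^{j/20},
\]
and the same holds for $I''$. The lengths $|Y_{I'}|$ and $|Y_{I''}|$ are weights on disjoint intervals. Expanding $(|Y_{I'}|+|Y_{I''}|)^{20}$ and using independence, we obtain
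\begin{equation}\label{rec2}
|I|^{-10}\,\E[\chi_I|Y_I|^{20}]\le2^{-8}\Lambda_0+C\big(\Lambda_0^{19/20}+\eta^{1/10}\Lambda_0\big).
\end{equation}
Here the constants $C$ are absolute. We fix $\Lambda_0$ large, so that the free chain satisfies (H1) and (H2) with $\Lambda_0/2$, and so that the right sides of \eqref{rec1} and \eqref{rec2} are at most $\Lambda_0$ for all small $\eta$.

Under $\mathbf B(T)$, H\"older's inequality also gives, for $|I|\le T$,
\[
\|k_I-G_{|I|}\|_{(|I|)}\le e+C\Lambda_0^{1/10}e^{9/10},\qquad e=\eta+\|q_{|I|}-G_{|I|}\|_1 .
\]
By Lemma \ref{free}(2) we can fix $\eta$ small and $\Lambda_1\ge\Lambda_0$ large so that this is at most $\eta_0$ whenever $|I|\ge\Lambda_1$. In particular, $\mathbf B(T)$ implies $\HH(\Lambda_1,T)$ if $a^2T\le1$.

For $|I|\le\Lambda_1$, Lemma \ref{local} gives $Z(I)\ge1-Ca$. So $\mathbf B(\Lambda_1)$ holds for small $a$. It remains to show that $\mathbf B(T)$ implies $\mathbf B(2T)$ when $T\ge\Lambda_1$ and $a^2T\le\eps_*^2$.

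Let $T<|I|\le2T$, and split $I$ arbitrarily into $I'$ and $I''$. Cut the longer of the two into halves. We obtain three pieces of length at most $T$, and the middle one is longer than $T/4$. By Lemma \ref{contact}, a contact between different pieces has probability at most $C\eps_*$ under the product of their weights $\chi$. If $\eps_*$ is small, $Z(I)$ is therefore at least half the product of the three values of $Z$. Hence $Z(I)\ge\frac12Z(I')Z(I'')$, which is (H3) with the constant $2$.

Now \eqref{rec1} and \eqref{rec2} give (H1) and (H2) up to length $2T$. Thus $\HH(\Lambda_1,2T)$ holds, since its condition (H4) involves only lengths below $T$. Finally we translate $I$ to $[0,|I|)$ and apply Proposition \ref{removal} with $m=L=|I|$ and $N=1$. The set $\Gamma^m$ imposes no constraint on $I$, so
\begin{equation}\label{tv}
\|k_I-q_{|I|}\|_1\le C(a^2|I|)^{9/20}.
\end{equation}
This is at most $\eta$ if $\eps_*$ is small, and $\mathbf B(2T)$ follows.
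\end{proof}

\subsection{Arbitrary coupling}

\begin{lemma}\label{stretch}
There are absolute constants $R$ and $\eps_1\in(0,\eps_*]$ such that the following holds for small $a$. Let $I_1,\dots,I_k$ be consecutive intervals of a common length $t\in[\Lambda_1,\eps_1^2/a^2]$, and let $\QQ=\chi_{I_1}\cdots\chi_{I_k}\PP$. Put
\[
F_j=\{Y_{I_j}\cdot e_1\ge\sqrt t/10,\ \operatorname{diam}X(I_j)\le R\sqrt t\}.
\]
Let $E_j$ be the event that $F_1,\dots,F_j$ occur and that there is no contact between two different intervals among $I_1,\dots,I_j$. Then $\QQ(E_k)\ge8^{-k}$.
\end{lemma}

\begin{proof}
Given the past of $I_j$, the density of $Y_{I_j}$ is within $\eta_0\le1/48$ of $G_t$ in $L^1$, by invariance and Lemma \ref{weak}. The first condition in $F_j$ has probability more than $0.4$ under $G_t$, and hence conditional probability at least $1/3$. The second condition is independent of the past. By (H2), (H3) and Kolmogorov's criterion, it fails with probability at most $1/12$ if $R$ is large. So $F_j$ has conditional probability at least $1/4$.

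Fix an integer $r_0\ge20R+10$. On $F_1\cap\dots\cap F_j$, the curve $X(I_j)$ is at distance at least $\sqrt t\ge a$ from $X(I_i)$ for all $i<j-r_0$. For $j-r_0\le i<j$, Lemma \ref{contact} gives $\QQ(I_i\con I_j)\le C\eps_1$, and this invariant event is independent of $E_{j-r_0-1}$. With $E_j$ the sure event for $j\le0$, we conclude that
\[
\QQ(E_j)\ge\tfrac14\QQ(E_{j-1})-Cr_0\eps_1\QQ(E_{j-r_0-1}).
\]
If $Cr_0\eps_18^{r_0}\le1/8$, induction gives $\QQ(E_j)\ge\QQ(E_{j-1})/8$ for all $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
Let $\eps_*^2<a^2|I|\le g_0^2$. Cut $I$ into $k=\lceil a^2|I|/\eps_1^2\rceil$ equal pieces $I_j$. The number $k$ is bounded in terms of $g_0$. Lemma \ref{stretch} gives $Z(I)\ge8^{-k}\prod_jZ(I_j)$, and hence $\chi_I\le8^k\prod_j\chi_{I_j}$. So (H1) and (H2) for $I$ follow from the same bounds for the pieces. For any splitting of $I$, at most one piece is cut, so
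\[
Z(I')Z(I'')\le2\prod_jZ(I_j)\le2\cdot8^kZ(I).
\]
Shorter intervals are covered by Lemma \ref{weak}. That lemma also gives (H4), once $\Lambda\ge\max\{\Lambda_1,g_0^2/\eps_*^2\}$.
\end{proof}

\section{The kinetic limit for the long loops}\label{s:long}
From now on $L\to\infty$ and $a\sqrt L\to g$. This section uses only the free chain.

\begin{proposition}\label{long}
Let $\delta\in(0,1)$, and let $A^\delta$ be the event that there is no contact in $[0,L)^2$ with $t-s\ge\delta L$. Let $\psi$ be a continuous function of finitely many values of the path, with $|\psi|\le1$. Then
\[
\E[\psi(\omega^L);A^\delta]\to\nu_0(\psi e^{-\beta J_\delta}).
\]
\end{proposition}

\begin{proof}
The marked times are $0$, $L$ and the times on which $\psi(\omega^L)$ depends. Constants may depend on $\delta$, $g$ and $\psi$.

\smallskip\noindent\textbf{Step 1: separated blocks.}
Fix $\eps\in(0,1)$. For integers $i$ put $B_i=[i,i+1-\eps)$, and let $\gamma_i$ be the path of directions on $B_i$. Let
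\[
\mathcal P=\{(i,j):i\ge0,\ j+1\le L,\ j-i\ge\delta L+1\},\qquad U_{ij}=\one_{\{B_i\con B_j\}} .
\]
Consider a contact that violates $A^\delta$ but lies in no $B_i\times B_j$ with $(i,j)\in\mathcal P$. Either it lies in one of $O(L)$ unit squares, or one of its times falls between two blocks. By Lemma \ref{gap},
\begin{equation}\label{blocks}
\E\Big|\one_{A^\delta}-\prod_{\mathcal P}(1-U_{ij})\Big|\le CaL^{-3/2}\big(L+(a+\eps)L^2\big)\le C\eps+o(1).
\end{equation}
Here $C$ does not depend on $\eps$. In the remaining steps it may.

Let $\kappa=\pi(1-\eps)^2/2$, fix a small $r>0$, and put
\[
\tilde U_{ij}=\kappa a\,G_{rL}(X_j-X_i).
\]
For large $L$, both $U_{ij}$ and $\tilde U_{ij}$ have the form $u_{ij}=u(X_j-X_i,\gamma_i,\gamma_j)$, where
\begin{equation}\label{u}
0\le u\le1,\qquad\int u\,dx\le Ca,\qquad\int|x|\,u\,dx\le Ca\big(1+\sqrt{rL}\big).
\end{equation}
No constant $C$ below depends on $r$. By \eqref{cut}, $\E u_{ij}\le CaL^{-3/2}\le CL^{-2}$.

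\smallskip\noindent\textbf{Step 2: two pairs.}
Let $(i,j)\ne(k,l)$ belong to $\mathcal P$, and let $u,u'$ satisfy \eqref{u}. We claim that
\begin{equation}\label{two}
\E[u_{ij}u'_{kl}]\le Ca^2L^{-3/2}\big(|i-k|+|j-l|\big)^{-3/2}.
\end{equation}
Arrange the three or four blocks involved in order. The gap between consecutive ones, $B_p$ and $B_{p'}$, has length at least $\eps(p'-p)$. So its kernel is at most $C(p'-p)^{-3/2}$. There is a gap $D$ that separates the blocks of exactly one pair and has $p'-p\ge\frac\delta2(|i-k|+|j-l|)$. There is also a gap $D'$ that separates the blocks of the other pair and has $p'-p\ge\delta L/3$. We apply \eqref{cut} to both gaps and bound the two kernels by their suprema. We integrate first over $Y_D$ and then over $Y_{D'}$. Each integration gives a factor $Ca$, and \eqref{two} follows.

\smallskip\noindent\textbf{Step 3: replacement.}
Telescoping gives
\[
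\prod_{\mathcal P}(1-U_{ij})-\prod_{\mathcal P}(1-\tilde U_{ij})=\sum_{\mathcal P}H_{ij}(\tilde U_{ij}-U_{ij}),
\]
where $H_{ij}$ is a product of factors $1-U_{kl}$ or $1-\tilde U_{kl}$ over the other pairs. We multiply by $\psi$ and take expectations. Let $h=\sqrt r$, and assume $h<\delta/4$. The terms with $j$ within $2hL$ of a marked time contribute at most $Ch$ in total.

For any other term let $W=[j-hL,j+1-\eps+hL)$. We delete from $H_{ij}$ all factors that have a block meeting $W$. For these factors, either $|l-j|\le hL+1$, or $|k-j|\le hL+1$ and then $|i-k|\ge\delta L/2$. The sum of $(|i-k|+|j-l|)^{-3/2}$ over them is therefore at most $C\sqrt{hL}$. By \eqref{two}, the deletion costs at most $C\sqrt h\,L^{-2}$.

Let $\Phi$ be the product of $\psi$ and the remaining factors. Then $|\Phi|\le1$, and $\Phi$ sees only the displacement $z$ of $W$. Let $n^\pm$ be the directions at the ends of $W$, and let $y=X_{j-hL}-X_i$. Applying \eqref{cut} to the two intervals of $W\setminus B_j$, we get
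\[
\E[\Phi u_{ij}]=\iint\PP(d\zeta_-)\,\PP(d\zeta_+)\int\Phi(\zeta_-,z,\zeta_+)\,K_u\,dz,
\]
where $\zeta_\pm$ are the future and the past of $W$, and
\[
K_u=\int\PP(d\gamma)\int u(x,\gamma_i,\gamma)\,q_{hL}(n^-,x-y,\gamma^-)\,q_{hL}\big(\gamma^+,z+y-x-Y(\gamma),n^+\big)\,dx .
\]
Here $\gamma$ is a path of directions on $B_j$, with end directions $\gamma^\pm$ and displacement $Y(\gamma)$. The distance between $B_i$ and $W$ is at least $\delta L/2$. So the law of $(\gamma_i,y,n^-)$ is at most $CL^{-3/2}\PP(d\gamma_i)\,dy\,dn^-$, and
\[
|\E[\Phi(\tilde U_{ij}-U_{ij})]|\le CL^{-3/2}\|K_{\tilde U}-K_U\|,
\]
with the norm of $L^1(\PP(d\gamma_i)\,dy\,dn^-dz\,dn^+)$.

We make two changes in $K_u$. Replacing both kernels $q_{hL}$ by $G_{hL}$ costs $o(a)$ in this norm, by \eqref{u} and Lemma \ref{free}(2). The product of the two Gaussians then differs from $G_{hL}(y)G_{hL}(z+y)$ by at most $C(1+|x|)/\sqrt{hL}$ in $L^1(dy\,dz)$. Hence, by \eqref{u},
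\[
\Big\|K_u-G_{hL}(y)G_{hL}(z+y)\int\PP(d\gamma)\int u(x,\gamma_i,\gamma)\,dx\Big\|\le Ca\sqrt{r/h}+o(a).
\]
For $\tilde U$ the double integral equals $\kappa a$. For $U$ it equals $\kappa a+o(a)$ in $L^1(\PP(d\gamma_i))$, by Lemma \ref{onsager}. All these errors are uniform in $(i,j)$. Summing over at most $L^2$ pairs, we obtain
\begin{equation}\label{replace}
\limsup_{L\to\infty}\Big|\E\Big[\psi\prod_{\mathcal P}(1-U_{ij})\Big]-\E\Big[\psi\prod_{\mathcal P}(1-\tilde U_{ij})\Big]\Big|\le Cr^{1/4}.
\end{equation}

\smallskip\noindent\textbf{Step 4: passing to the limit.}
For fixed $r$ we have $\max\tilde U_{ij}=O(L^{-2})$ and
\[
\sum_{\mathcal P}\tilde U_{ij}=3^{3/2}\kappa\,a\sqrt L\cdot L^{-2}\sum_{\mathcal P}p_r\big(\omega^L(j/L)-\omega^L(i/L)\big).
\]
By Lemma \ref{free}(3), the second expectation in \eqref{replace} converges to
\[
\nu_0\big(\psi\exp(-(1-\eps)^2\beta J_{\delta,r})\big).
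\]
We let $r\to0$ and then $\eps\to0$, and use \eqref{blocks} and \eqref{replace}.
\end{proof}

\section{Long-chain asymptotics}\label{s:proofs}
We now combine the previous sections. Let $\Gamma$ be the set of all pairs with $t-s\ge2a$, so that $\PP_{a,L}=\chi_{[0,L)}\PP$. By Proposition \ref{apriori}, $\HH(\Lambda,L)$ holds for large $L$, with $\Lambda$ depending only on $g$.

\subsection{Convergence to the Edwards measure}

\begin{proof}[Proof of Theorem \ref{main}]
By (H2) and (H3),
\begin{equation}\label{tight}
\E_{a,L}|\omega^L(t)-\omega^L(s)|^{20}\le C|t-s|^{10}.
\end{equation}
So the laws of $\omega^L$ are tight. Let $\mu$ be a limit point, and let $\psi$ be as in Proposition \ref{long}. That proposition, applied to $\psi$ and to $1$, gives $\E_{\Gamma^{\delta L}}\psi(\omega^L)\to\nu_{\beta,\delta}(\psi)$. Proposition \ref{removal} with $m=\delta L$ then gives
\begin{equation}\label{final}
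|\mu(\psi)-\nu_{\beta,\delta}(\psi)|\le C\delta^{1/20},
\end{equation}
with $C$ independent of $\delta$. Letting $\delta\to0$, we see that $\mu$ and $\nu_\beta$ have the same finite-dimensional distributions. Hence $\mu=\nu_\beta$.
\end{proof}

\begin{remark}
The bound \eqref{tight} holds for every $\Gamma$, so it passes to $\nu_{\beta,\delta}$ uniformly in $\delta$. Together with \eqref{final}, this proves again that $\lim_{\delta\to0}\nu_{\beta,\delta}$ exists for every $\beta\ge0$. The constructions in \cite{W1,B93} are thus needed only to name the limit.
\end{remark}

\subsection{Further properties}

\begin{proof}[Proof of Theorem \ref{props}]
(1) Split off unit intervals one at a time. By \eqref{ratio} and Lemma \ref{local}, each costs a factor at least $e^{-Ca}$. This gives the lower bound.

By Lemma \ref{free}(2), we can fix $T\ge2$ such that $q_T\ge c>0$ for $|x|\le3$. By \eqref{cut} and Lemma \ref{onsager}, the event $[0,1)\con[T+1,T+2)$ has probability at least $c'a$ for small $a$. Its translates by multiples of $T+2$ are independent. This gives the upper bound.

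(2) This follows from Theorem \ref{main} and the uniform integrability given by \eqref{tight}.

(3) Fix $h\in(0,1)$ and split $[0,L)$ into $I'=[0,(1-h)L)$ and $I''$. By Lemma \ref{contact}(2), $\PP_{a,L}$ is within $C\sqrt h$ of $\chi_{I'}\chi_{I''}\PP$ in total variation. As in \eqref{tv}, Proposition \ref{removal} and Lemma \ref{free}(2) give $\|k_{I''}-G_{hL}\|_1\le Ch^{9/20}+o(1)$. So the density of $(\omega^L(1),n_L)$ is within $Ch^{9/20}+o(1)$, in $L^1$, of
\[
(x,n)\mapsto\E_{a,L}\,p_h\big(x-\omega^L(1-h)\big).
\]
This function does not depend on $n$. It converges in $L^1$, by Theorem \ref{main} and Scheff\'e's lemma. Since $h$ is arbitrary, the densities are Cauchy in $L^1$ and their limit does not depend on $n$. Theorem \ref{main} identifies the limit.

(4) Apply Lemma \ref{stretch} with $t=L/k$, where $k$ is fixed and so large that $a^2t\le\eps_1^2$ and $R\sqrt{3/k}\le b/2$. Up to a $\QQ$-null set, $E_k$ implies that there is no contact and that $\min\omega^L_1\ge-b/2$. As $\PP_{a,L}=\QQ(\,\cdot\mid A_{[0,L)})$, we get $\PP_{a,L}(\min\omega_1^L\ge-b/2)\ge8^{-k}$. This set of paths is closed, so $\nu_\beta(\mathcal O_b)\ge8^{-k}$.

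It remains to show that $\nu_\beta(\partial\mathcal O_b)=0$. For $s\in(0,1)$ and $K,\eta>0$, (H3), (H1) and \eqref{cut} give
\[
\PP_{a,L}\Big(|\omega^L(s)|<K,\ \big|\min_{[s,1]}\omega^L_1+b\big|<\eta\Big)\le Cs^{-3/2}K^2\eta .
\]
This set of paths is open, so the bound passes to $\nu_\beta$. Hence $\nu_\beta(\min_{[s,1]}\omega_1=-b)=0$ for every $s\in(0,1)$. A path from the origin that lies in $\partial\mathcal O_b$ belongs to one of these null sets with $s$ rational.
\end{proof}

\appendix
\section{The fundamental solution of the free equation}\label{app}

\begin{proof}[Proof of Lemma \ref{free}]
We begin with (3). Since $\Delta_nn=-2n$, the process $X_t+(n_t-n_0)/2$ is a martingale with bracket $\frac12\int_0^t(\mathrm{Id}-n_s\otimes n_s)\,ds$. By the ergodic theorem the bracket is asymptotic to $\frac t3\mathrm{Id}$. The martingale invariance principle gives the convergence to $\nu_0$. The moment bound follows from the Burkholder--Davis--Gundy inequality for $t\ge1$, and from $|X_t|\le t$ for $t\le1$.

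For (1) we use a theorem of Wei \cite[Theorem 1.3]{Wei}: if $H$ is an m-accretive operator on a Hilbert space, then $\|e^{-tH}\|\le e^{\pi/2-t\Psi}$, where
\[
\Psi=\inf\{\|(H-i\lambda)u\|:\lambda\in\R,\ u\in D(H),\ \|u\|=1\}.
\]
Take $H=-\Delta_n-i\xi\cdot n$ on $L^2(\Sp)$, with $\xi\ne0$. Let $\|u\|=1$, $r=\|(H-i\lambda)u\|$ and $m(n)=\xi\cdot n+\lambda$. Testing with $u$ and taking real parts gives $\|\nabla u\|^2\le r$. Testing with $mu$ and taking imaginary parts gives $\|mu\|^2\le r\|mu\|+|\xi|\,\|\nabla u\|$. Hence
\[
\|mu\|^2\le r^2+2|\xi|\sqrt r .
\]
The band $\{|m|\le h|\xi|\}$ has measure at most $h$. By the Sobolev inequality $\|u-\int u\|_4\le C\|\nabla u\|$, the integral of $|u|^2$ over the band is at most $2h+Cr\sqrt h$. This is at most $1/2$ for $h=c(1+r)^{-2}$. Therefore $h^2|\xi|^2/2\le r^2+2|\xi|\sqrt r$, which gives $|\xi|\le C(1+r)^4\sqrt r$. We conclude that $\Psi\ge c\min\{|\xi|^2,|\xi|^{2/9}\}$.

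By the Feynman--Kac formula, the integral kernel of $e^{-tH}$ is the Fourier transform in $x$ of the law of $\tau_{[0,t)}$. We denote it by $\hat q_t(n,\xi,n')$. It is dominated by the heat kernel of the sphere, whose squared $L^2$ norm in one variable is at most $C(1+1/t)$. Writing $e^{-tH}=(e^{-tH/3})^3$, we obtain
\begin{equation}\label{fourier}
|\hat q_t(n,\xi,n')|\le C(1+1/t)\exp\big(-ct\min\{|\xi|^2,|\xi|^{2/9}\}\big).
\end{equation}
Fourier inversion shows that $q_t$ exists and is at most $C(1+1/t)(t^{-3/2}+t^{-27/2})$. This proves (1).

For (2) let $s=t^{1/4}$. Replacing $X_t$ by $X_{t-s}-X_s$ changes $\hat q_t(n,\xi/\sqrt t,n')$ by $O(|\xi|t^{-1/4})$. The heat kernel of the sphere at time $s$ tends to $1$ uniformly. So (3) gives $\hat q_t(n,\xi/\sqrt t,n')\to e^{-|\xi|^2/6}$, uniformly in $n,n'$. By \eqref{fourier} and dominated convergence, $t^{3/2}\|q_t-G_t\|_\infty\to0$. The $L^1$ convergence follows from Scheff\'e's lemma.
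\end{proof}

\end{document}
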